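\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}
\newcommand{\tw}{\mathbf{tw}}
\newcommand{\sig}{\mathsf{sig}}
\newcommand{\ann}{\mathsf{ann}}
\newcommand{\inter}{\mathsf{int}}
\newcommand{\Oh}{\mathcal{O}}

\title{\bf\Large Scattered Linkages in Minor-Closed Graph Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
A family of paths is \emph{$r$-scattered} if any two of them are at distance more than $r$. Deciding whether $k$ given pairs of vertices can be joined by such a family is fixed-parameter tractable on every fixed surface, for every fixed $r$. We determine for which $r$ this extends to all proper minor-closed classes. For $r=1$, which is the \textsc{Induced Disjoint Paths} problem, we give an algorithm for $K_h$-minor-free graphs with running time $f_h(k)\cdot n^{c_h}$. For every $r\geq 2$, we show that the problem is {\sf NP}-complete on a proper minor-closed class already for $k=3$.
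The algorithm rests on an irrelevant vertex theorem of a new shape. In arbitrary graphs, no bounded number of nested cycles insulates a vertex from induced linkages: for fixed $k\geq2$, the right number is $\Theta(\log n)$. In almost-embedded graphs, $f(k)+\Oh(\log n)$ cycles suffice, and the coefficient of $\log n$ does not depend on $k$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Scattered Disjoint Paths Problem}

Fix an integer $r\geq 0$. The input of \textsc{$r$-Scattered Disjoint Paths} is an $n$-vertex graph $G$ with $k$ pairs of terminals $(s_1,t_1),\dots,(s_k,t_k)$. The question is whether there are paths $P_1,\dots,P_k$, with $P_i$ joining $s_i$ to $t_i$, that are pairwise at distance more than $r$ in $G$.

The case $r=0$ is the \textsc{Disjoint Paths} problem, which Robertson and Seymour~\cite{RS13} showed to be fixed-parameter tractable ({\sf FPT}) in $k$ on all graphs. The case $r=1$, called \textsc{Induced Disjoint Paths}, is {\sf NP}-complete already for $k=2$~\cite{Fel89,Bie91}. For fixed $k$, Kawarabayashi and Kobayashi solved it in linear time on planar graphs~\cite{KK12} and in polynomial time on graphs of bounded genus~\cite{KK09}.

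Golovach, Stamoulis, and Thilikos~\cite{GST23} proved that model checking for {\sf FOL+SDP}, first-order logic with predicates for $r$-scattered paths, is {\sf FPT} on graphs of bounded genus. For $r=0$ their theorem covers every proper minor-closed class, which raises the question whether the same is true for $r\geq1$. Aboulker, Bonnet, Picavet, and Trotignon~\cite{ABPT25} showed that induced paths are hard to find in string graphs of bounded degree and bounded twin-width. They also recorded as an unproved belief that \textsc{Induced Disjoint Paths}, and possibly all of {\sf FOL+SDP}, is tractable on classes excluding a minor.

\subsection{The irrelevant vertex technique}

The algorithms of~\cite{RS13,KK12,GST23} repeatedly delete a vertex that no solution needs, until the treewidth is bounded. For $r=0$, such a vertex is supplied by the Unique Linkage Theorem~\cite{RS21,RS22}. If a planar part of the graph contains $f(k)$ nested cycles and no terminal, then every solution can be rerouted to avoid the innermost cycle, whatever the rest of the graph looks like. See~\cite{KW10,AKKLST17,CGKTW26} for bounds on $f$.

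Our starting point is the combing lemma of Golovach, Stamoulis, and Thilikos~\cite{GST22}, which refines this rerouting and is stated for every $r$. It assumes that the host graph belongs to a class in which large treewidth makes some vertex unnecessary for $r$-scattered linkages. For $r\geq 1$, that paper verifies the assumption for graphs of bounded genus. What has been missing is an understanding of scattered linkages in the presence of the other two ingredients of minor-free graphs: vortices and apices.

\subsection{Our results}

We show that the answer changes between $r=1$ and $r=2$.

\begin{theorem}\label{thm:fpt}
For every $h$ there are a constant $c_h$ and a computable function $f_h$ such that \textsc{Induced Disjoint Paths} can be solved in time $f_h(k)\cdot n^{c_h}$ on $K_h$-minor-free graphs.
\end{theorem}

\begin{theorem}\label{thm:hard}
There is an $h$ such that, for every $r\geq 2$, \textsc{$r$-Scattered Disjoint Paths} is {\sf NP}-complete on $K_h$-minor-free graphs, even for $k=3$.
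\end{theorem}

\begin{corollary}
Unless ${\sf P}={\sf NP}$, \textsc{$r$-Scattered Disjoint Paths} is {\sf FPT} in $k$ on every proper minor-closed class if and only if $r\leq 1$.
\end{corollary}

The algorithm of Theorem~\ref{thm:fpt} also decides, within the same time bound, whether $k$ given vertices lie on an induced cycle or on an induced path. Theorem~\ref{thm:hard} shows that, unless ${\sf P}={\sf NP}$, the meta-theorem for {\sf FOL+SDP} does not extend to minor-closed classes. We also observe that the logic with predicates for induced paths alone is intractable there (Proposition~\ref{prop:logic}).

\paragraph{Logarithmic insulation.}
Theorem~\ref{thm:fpt} does not come from a direct analogue of the Unique Linkage Theorem. In general graphs that analogue is false, and we find what replaces it.

\begin{theorem}[Informal]\label{thm:informal}
Consider nested cycles in a planar, terminal-free part of an $n$-vertex graph, and an induced linkage with $k$ paths. The number of cycles needed to guarantee a rerouting that avoids the innermost one is
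\begin{enumerate}
\item at most $f(k)\cdot\log n$ in every graph;
\item at least $\Omega(\log n)$ in some graphs, even for $k=2$;
\item at most $f(k)+c\cdot\log n$ if the graph is embedded in a fixed surface up to a bounded number of vortices of bounded depth. Here $c$ depends only on the depth.
\end{enumerate}
\end{theorem}

The first bound would only lead to running time $n^{f(k)}$. It is the additive form of the third bound that gives fixed-parameter tractability.

Three questions remain open. We do not know whether the logarithmic term in the third bound is needed, whether the exponent in Theorem~\ref{thm:fpt} can be made independent of $h$, or whether Theorem~\ref{thm:hard} holds for $k=2$.

\paragraph{Organization of the paper.}
Section~\ref{sec:overview} sketches the proofs. Section~\ref{sec:prelim} contains the definitions and the formal version of Theorem~\ref{thm:informal}, which is proved in Section~\ref{sec:reroute}. Theorems~\ref{thm:fpt} and~\ref{thm:hard} are proved in Sections~\ref{sec:algo} and~\ref{sec:hard}.

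\section{Overview of the two main proofs}\label{sec:overview}

\subsection{Induced linkages}

\paragraph{Clean grids.}
As in~\cite{RS22,AKKLST17,GST22}, we study a linkage $L$ that uses as little as possible outside the nested cycles. The parts of the cycles not used by $L$ are \emph{connectors}. Kawarabayashi and Kobayashi~\cite{KK12} contract pieces of $L$ so that disjoint paths in the contracted graph expand to induced ones. This works if each connector is adjacent to at most two pieces. So a large grid made of such \emph{clean} connectors allows us to improve $L$, by the Unique Linkage Theorem.

The difficulty is a connector adjacent to three pieces. It cannot be used to join two of them while the third belongs to another path. Every large grid must therefore contain such a \emph{branching} connector.

\paragraph{Mountains.}
A \emph{mountain} is a part of $L$ that leaves a vortex and returns to it, cutting off a disk. Only boundedly many paths of $L$ enter that disk, so inside it we can apply the Unique Linkage Theorem with a parameter that does not depend on $k$. Hence a high mountain contains two side-by-side mountains that are lower by only a constant. This doubling bounds the height of mountains by $\Oh(\log n)$. Above the mountains, Euler's formula leaves room for only $\Oh(k)$ branching connectors, and $f(k)$ more cycles produce a clean grid.

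\paragraph{The algorithm.}
We work upwards in the tree decomposition of the Graph Minor Structure Theorem. An apex on an induced path has at most two neighbors in the solution, and we guess them. Deleting irrelevant vertices then reduces the treewidth to $f(k)+\Oh(\log n)$. On such graphs we use the branch decompositions of Dorn, Fomin, and Thilikos~\cite{DFT12}, whose dynamic programming tables have single-exponential size with a base independent of $k$.

\subsection{Linkages at larger distance}

For $r\geq 2$, an apex can put many vertices close to one terminal while being unusable itself. This reserves those vertices for one path. With reserved edges, a vortex can choose which of two paths runs through each column of a planar grid, and the rows of the grid can test the clauses of a formula.

\section{Preliminaries}\label{sec:prelim}

\subsection{Definitions}

Logarithms have base $2$, and $\tw(G)$ is the treewidth of $G$. For a vertex set or subgraph $X$, we write $N(X)$ for the set of vertices outside $X$ with a neighbor in $X$, and $N[X]$ for $N(X)$ together with the vertices of $X$. Two vertex sets \emph{touch} if they intersect or are joined by an edge. The interior of a closed disk $\Delta$ is $\inter(\Delta)$.

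\paragraph{Linkages.}
A \emph{linkage} is a subgraph whose components are paths; single vertices are allowed. The ends of the paths are its \emph{terminals}, and the way in which the paths pair them is its \emph{pattern}. Linkages with the same pattern are \emph{equivalent}. A linkage is \emph{induced} if it is an induced subgraph. Taking shortest paths gives the following.

\begin{observation}\label{obs:sets}
If $Z_1,\dots,Z_k$ are pairwise non-touching connected sets with $s_i,t_i\in Z_i$, then their union contains an induced linkage joining each $s_i$ to $t_i$.
\end{observation}

\begin{proposition}[Unique Linkage Theorem~\cite{RS21,KW10}]\label{prop:ul}
There is a computable non-decreasing function $\lambda$, with $\lambda(k)\geq k$, such that the following holds. If a linkage $L$ with at most $k$ paths contains all vertices of a graph $H$ and $\tw(H)>\lambda(k)$, then $H$ contains a linkage $L'\neq L$ equivalent to $L$.
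\end{proposition}

This also holds for multigraphs: a copy of an edge of $L$ can be swapped for that edge, and all other copies can be deleted.

\paragraph{Embeddings with vortices.}
A \emph{$(g,b,d)$-embedding} of $G$ writes $G$ as the edge-disjoint union of a graph $G_0$, drawn in a closed surface $\Sigma$ of Euler genus at most $g$, and at most $b$ pairwise disjoint graphs called \emph{vortices}. Each vortex $W$ comes with
\begin{itemize}
\item a closed disk in $\Sigma$ that meets the drawing exactly in the vertices of $W\cap G_0$, and
\item a path decomposition $(X_1,\dots,X_q)$ with bags of size at most $d$, and points $\omega_1,\dots,\omega_q$ in this cyclic order on the boundary of the disk, such that every vertex of $W\cap G_0$ is drawn at some $\omega_i$ and belongs to $X_i$.
\end{itemize}
The vortex disks are pairwise disjoint. We assume $d\geq1$.

In an embedding \emph{with flaps}, the union may also include any number of \emph{flaps}. A flap is a graph with at most $d$ vertices, at most three of which, its \emph{attachments}, lie in $G_0$. Its other vertices belong to no other part. Each flap has a closed disk, its \emph{cell}, that meets the drawing exactly in the attachments, which lie on its boundary. All cells and vortex disks have disjoint interiors.

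\begin{proposition}[\cite{JW13}]\label{prop:jw}
For all $g,b,d$ there is an $h$ such that every graph that has a $(g,b,d)$-embedding with flaps is $K_h$-minor-free.
\end{proposition}

(Flaps are not mentioned in~\cite{JW13}, but they are clique-sums with graphs of bounded size.)

\paragraph{Nests.}
A \emph{nest} is a sequence $C_1,\dots,C_m$ of disjoint cycles of $G_0$ that bound closed disks $D_1\supseteq\dots\supseteq D_m$, where $D_1$ is disjoint from all vortex disks.

\subsection{Main result}

\begin{theorem}\label{thm:main}
There is an absolute constant $c_0$ with the following property. Let $G$ be a graph with $n\geq2$ vertices and a $(g,b,d)$-embedding without flaps, and let $C_1,\dots,C_{\alpha+\beta}$ be a nest. Let $L$ be an induced linkage with at most $k$ paths and no terminal in $D_{\alpha+1}$. If
\[
\alpha\geq c_0\cdot\lambda(\min\{k,2d\})\cdot\log n
\qquad\text{and}\qquad
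\beta\geq c_0\cdot(\lambda(k)+g+b),
\]
then there is an induced linkage equivalent to $L$ that uses only vertices of $L$ and of the nest, and avoids $D_{\alpha+\beta}$.
\end{theorem}

Terminals are allowed between the first $\alpha$ cycles. This matters for the algorithm, since finding $\log n$ cycles around a terminal-free disk could cost a factor $\sqrt k$ in the treewidth.

\subsection{Implications for arbitrary graphs}

Call $G$ \emph{partially drawn} in a closed disk $\Delta$ if $G=G_0\cup W$, where $G_0$ is drawn in $\Delta$ and all vertices of $G_0\cap W$ lie on the boundary of $\Delta$. We can view $W$ as one vortex on the sphere, with every bag equal to $V(W)$. Theorem~\ref{thm:main} then gives the following.

\begin{corollary}\label{cor:all}
Let $G$ be an $n$-vertex graph partially drawn in $\Delta$, and let $L$ be an induced linkage with at most $k$ paths and no terminal in $\inter(\Delta)$. If $\inter(\Delta)$ contains a nest of at least $c_1\lambda(k)\log n$ cycles, where $c_1$ is an absolute constant, then some induced linkage equivalent to $L$ avoids its innermost disk.
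\end{corollary}

The dependence on $n$ is optimal.

\begin{theorem}\label{thm:lower}
For every $m$ there is a graph with $\Oh(5^m)$ vertices, partially drawn in a disk $\Delta$, with a nest of $m$ cycles in $\inter(\Delta)$ and an induced linkage $L$ of two paths, such that $L$ has no terminal in $\inter(\Delta)$, meets $\inter(D_m)$, and is the only induced linkage with its pattern.
\end{theorem}

\section{How to reroute an induced linkage}\label{sec:reroute}

Sections~\ref{sub:min}--\ref{sub:end} prove Theorem~\ref{thm:main}, and we keep its notation throughout them. Section~\ref{sub:lower} proves Theorem~\ref{thm:lower}.

\subsection{Minimal linkages}\label{sub:min}

Keep every second cycle of the nest, including the last one. Rename the kept cycles $C_1,\dots,C_m$ and their disks $D_1,\dots,D_m$. No edge joins two of these cycles. Let $C_a$ be the first kept cycle among the last $\beta$ original ones. Then $D_a$ contains no terminal, $a\geq\alpha/2$, and $m-a\geq\beta/2-1$.

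Among the induced linkages equivalent to $L$ that use only vertices of $L$ and of $C_1,\dots,C_m$, choose one with the fewest vertices outside the cycles, and call it $L$ again. Delete from $G$ every vertex that is neither on $L$ nor on one of the cycles. We will show that $L$ avoids $D_m$.

A vertex is \emph{essential} if it is on none of the cycles. By Observation~\ref{obs:sets} and the choice of $L$:
\begin{itemize}
\item[(M)] If pairwise non-touching connected sets contain the respective terminal pairs of $L$, then together they contain every essential vertex.
\end{itemize}

The \emph{level} of a vertex is the largest $j$ such that it lies in $D_j$, or $0$ if there is none. We will use two facts that follow from the cycles being non-adjacent. First, all edges incident with $C_j$, including their ends, lie strictly between $C_{j-1}$ and $C_{j+1}$ (where these exist). In particular, vertices of $N[C_j]$ have level $j-1$ or $j$. Second, every path from $C_j$ to $C_{j+1}$ has an essential vertex strictly between these two cycles.

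\begin{lemma}\label{lem:short}
Let $\Delta\subseteq\Sigma$ be a closed disk whose boundary consists of a subpath $A$ of $L$ and a curve $\gamma$ with the same ends. Suppose that $\gamma$ meets no edge incident with $C_j$, and that $C_j$ separates $\gamma$ from an essential vertex $z$ of $A$. Then $\inter(\Delta)$ contains a vertex of $V(L)\cap N[C_j]$.
\end{lemma}

\begin{proof}
Consider the subpaths of $C_j$ that have both ends on $A$ and otherwise lie in $\inter(\Delta)$. One of them, say $Q$, has $z$ strictly between its ends on $A$. Indeed, otherwise a curve through $\inter(\Delta)$ would join $z$ to $\gamma$ without meeting $C_j$.

All neighbors of internal vertices of $Q$ lie in $\inter(\Delta)$ or on $A$. If the conclusion fails, then $Q$ touches no path of $L$ other than the one containing $A$. Replacing the part of $A$ between the ends of $Q$ by $Q$ avoids $z$, contrary to (M).
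\end{proof}

\paragraph{Arcs.}
Remove from $\Sigma$ the interiors of the vortex disks. For each terminal that is in no vortex, also remove a small open disk whose closure meets the drawing only in that terminal. Call the resulting surface with boundary $\Sigma^\circ$. Its Euler characteristic satisfies
\begin{equation}\label{eq:chi}
\chi(\Sigma^\circ)\geq 2-g-b-2k .
\end{equation}
An \emph{arc} is a maximal subpath of $L\cap G_0$ that has at least one edge and no internal vertex in a vortex. An arc meets the boundary of $\Sigma^\circ$ exactly in its two ends, and distinct arcs can share only ends. Every vertex of $L$ drawn in the interior of $\Sigma^\circ$ is an internal vertex of a unique arc.

\subsection{Minimal linkages contain no clean grid}

A \emph{connector} is a component of $G-V(L)$. The vertices of a connector lie on a single cycle, and distinct connectors do not touch.

Let $4\leq j\leq m-3$, and let $\ann_j$ be the open annulus between $C_{j-3}$ and $C_{j+3}$. Call two vertices of $V(L)\cap N[C_j]$ equivalent if they are joined by a subpath of $L$ that is drawn in $\ann_j$. A \emph{$j$-piece} is the shortest subpath of $L$ containing an equivalence class. The $j$-pieces are disjoint and lie in $\ann_j$, and they contain all neighbors of the connectors on $C_j$. A connector on $C_j$ is \emph{clean} if its neighbors lie in at most two $j$-pieces, and \emph{branching} otherwise.

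\begin{lemma}\label{lem:loop}
Let $K$ be a connector on $C_j$, where $4\leq j\leq m-3$. Let $x,y$ be neighbors of $K$ that lie on the same arc but in different $j$-pieces. Let $A$ be the subpath of this arc from $x$ to $y$, and let $R$ be a path from $x$ to $y$ with non-empty interior contained in $K$. Then the cycle $A\cup R$ does not bound a disk in $\Sigma^\circ$.
\end{lemma}

\begin{proof}
Suppose that it bounds a disk $\Delta$. An arc that entered $\inter(\Delta)$ would be trapped there, because it cannot cross $A$ or $R$ and must end on the boundary of $\Sigma^\circ$. So $\inter(\Delta)$ contains no vertex of $L$.

Since $x$ and $y$ are in different pieces, $A$ meets $C_{j+3}$ or $C_{j-3}$. Hence $C_{j+2}$ or $C_{j-2}$ separates $R$ from an essential vertex of $A$. The path $R$ lies strictly between $C_{j-1}$ and $C_{j+1}$, so it meets no edge incident with $C_{j+2}$ or $C_{j-2}$. Lemma~\ref{lem:short} now gives a contradiction.
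\end{proof}

A \emph{clean grid} of order $\tau$ on a set $\mathcal P$ of paths of $L$ consists of the following.
\begin{itemize}
\item A set $J$ of $\tau$ integers between $4$ and $m-3$, any two of which differ by at least $6$.
\item For each $j\in J$ a \emph{row}, which is either $C_j$ or a subpath of $C_j$ with both ends on $L$.
\item $\tau$ \emph{columns}, which are subpaths of members of $\mathcal P$.
\end{itemize}
We require that:
\begin{enumerate}
\item[(i)] every row meets every column;
\item[(ii)] no $j$-piece with $j\in J$ meets two columns;
\item[(iii)] every connector that meets a row is clean;
\item[(iv)] every vertex of $L$ that lies on a row, or is adjacent to a connector meeting a row, belongs to a member of $\mathcal P$.
\end{enumerate}

\begin{lemma}\label{lem:grid}
There is no clean grid of order $\lambda(\kappa)+2$ on a set of at most $\kappa$ paths.
\end{lemma}

\begin{proof}
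Suppose there is one, of order $\tau=\lambda(\kappa)+2$. In this proof a \emph{piece} is a $j$-piece on a member of $\mathcal P$, for some $j\in J$. The annuli $\ann_j$ with $j\in J$ are disjoint, so the pieces are disjoint.

A \emph{link} is the subpath of $L$ between two consecutive pieces. A link starts in some $N[C_j]$ and leaves $\ann_j$, so it has an essential internal vertex. If a member of $\mathcal P$ contains a piece, then its parts before the first piece and after the last piece are its \emph{tails}.

Let $H$ be the multigraph whose vertices are the pieces. It has an edge for each link, and an edge for each connector that meets a row and has neighbors in two pieces. The pieces and links form a linkage $L_H$ that has at most $\kappa$ paths and contains all vertices of $H$.

The pieces meeting a column form a connected subgraph of $H$, and by (ii) these $\tau$ subgraphs are disjoint. The same holds for the rows. Indeed, two vertices of $L$ that are consecutive along a row are either adjacent, and then lie in one piece, or are neighbors of a common clean connector. By (i), the unions of a row subgraph and a column subgraph pairwise intersect. Fewer than $\tau$ vertices miss some row subgraph and some column subgraph. So these unions form a bramble of order at least $\tau$, and $\tw(H)\geq\tau-1>\lambda(\kappa)$ by~\cite{ST93}.

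By Proposition~\ref{prop:ul}, $H$ has a linkage $L'\neq L_H$ equivalent to $L_H$. It omits some link, since otherwise it would equal $L_H$. For each path of $L'$, take the union of its pieces, the interiors of its links, its connectors, and the two tails at its ends. Keep also the paths of $L$ that contain no piece.

We obtain connected sets containing the respective terminal pairs, and no two of them touch. To see this, recall that $L$ is induced. Two pieces do not touch. The interior of a link, or a tail, touches only the pieces next to it on $L$. A connector that we use touches only the two pieces it joins. Finally, the sets miss the interior of the omitted link, which contains an essential vertex. This contradicts (M).
\end{proof}

\subsection{Mountains have logarithmic height}

For each terminal that lies in a vortex, \emph{mark} one point $\omega_i$ whose bag contains it. There are at most $2k$ marks.

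An arc $A$ is a \emph{mountain} if, together with a closed interval of the boundary of a vortex disk that contains no mark, it bounds a closed disk $\Delta_A\subseteq\Sigma^\circ$. This interval is the \emph{base} of $A$. The disk is unique, because if both sides of $A$ qualified then $L$ would have no terminals. Every arc that meets $\inter(\Delta_A)$ is a mountain whose disk is contained in $\Delta_A$. The disks of two such mountains are nested or have disjoint interiors. The \emph{height} of a mountain is the largest level of one of its vertices.

\begin{lemma}\label{lem:few}
If $A$ is a mountain, then at most $2d$ paths of $L$ meet $\Delta_A$.
\end{lemma}

\begin{proof}
Let the ends of $A$ be at $\omega_i$ and $\omega_j$. We show that every path $P$ of $L$ that meets $\Delta_A$ meets $X_i\cup X_j$. Suppose not. Then $P$ is disjoint from $A$.

Let $U$ consist of the vertices drawn in $\Delta_A$ and the vertices in bags whose points lie on the base. Consider a vortex vertex in $U\setminus(X_i\cup X_j)$. Its bags form an interval that avoids $i$ and $j$, so all their points lie on the base. In particular, if this vertex is drawn, then it is drawn on the base. It follows that $P$ cannot leave $U$ along a vortex edge. Nor can it leave along an edge of $G_0$, since it cannot cross $A$.

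So a terminal of $P$ lies in $U\setminus(X_i\cup X_j)$. If it is in a vortex, then its mark is on the base. Otherwise it is a point of $\Delta_A$ on the boundary of $\Sigma^\circ$ and not on the base. Both are impossible.
\end{proof}

Put $\kappa=\min\{k,2d\}$, $\tau=\lambda(\kappa)+2$, and $\delta=8\tau+3$.

\begin{lemma}\label{lem:double}
If $A$ is a mountain of height $\ell\geq\delta+5$, then $\Delta_A$ contains two mountains of height at least $\ell-\delta$ whose disks have disjoint interiors.
\end{lemma}

\begin{proof}
Suppose not. Then the mountains in $\Delta_A$ of height at least $\ell-\delta$ have pairwise nested disks. We construct a clean grid.

A mountain $A'$ of height $\ell'\geq3$ has an essential vertex strictly inside $C_{\ell'-1}$. Apply Lemma~\ref{lem:short} to $\Delta_{A'}$, its base, and this cycle. It gives a mountain of height at least $\ell'-2$ that meets $\inter(\Delta_{A'})$. Starting from $A$, we obtain distinct mountains $A=A_1,\dots,A_\tau$ with decreasing disks, all of height at least $\ell-2\tau$. These are the columns. Condition (ii) holds because a piece that meets an arc lies within that arc and contains no vortex vertex.

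Let $J$ be the set of multiples of $6$ between $\ell-\delta+1$ and $\ell-2\tau-3$. This range contains $6\tau$ integers, so $|J|=\tau$. For $j\in J$, the cycle $C_j$ meets both $A_\tau$ and $A_1$. Follow it from a vertex of $A_\tau$ until it first reaches $A_1$. The resulting row lies in $\Delta_A$ and meets every column, so (i) holds.

Let $K$ be a connector meeting this row. It lies in $\inter(\Delta_A)$, so its neighbors lie in $\Delta_A$. Thus (iv) holds for the set $\mathcal P$ of paths meeting $\Delta_A$, and $|\mathcal P|\leq\kappa$ by Lemma~\ref{lem:few}.

The neighbors of $K$ have level at least $j-1\geq\ell-\delta$, so they lie on mountains with pairwise nested disks. Every cycle drawn in $\Delta_A$ bounds a disk. By Lemma~\ref{lem:loop}, neighbors in different pieces therefore lie on different mountains. If there were three such mountains, the middle one would separate the other two in $\Delta_A$, although $K$ joins them. So $K$ is clean and (iii) holds. This contradicts Lemma~\ref{lem:grid}.
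\end{proof}

\begin{lemma}\label{lem:low}
Every mountain has height less than $5+\delta\lceil\log n\rceil$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:double} and induction on $i$, the disk of a mountain of height at least $5+i\delta$ contains at least $2^i$ mountains. There are fewer than $n$ arcs.
\end{proof}

We have $a\geq\alpha/2$ and $\delta=\Oh(\lambda(\kappa))$. So if $c_0$ is large enough, no mountain meets $D_a$.

\subsection{Few connectors branch above the mountains}

\begin{lemma}\label{lem:euler}
The cycles $C_j$ with $a+3\leq j\leq m-3$ carry at most $8k+2g+2b$ branching connectors in total.
\end{lemma}

\begin{proof}
Let $y\geq1$ be the number of these connectors. For each of them choose neighbors in three different pieces, and join them through the connector by a subdivided $K_{1,3}$. Call this tree a \emph{claw} and its leaves \emph{feet}. The feet lie in $D_a$, so they are internal vertices of arcs that are not mountains. Distinct claws can share only feet.

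Let $x$ be the number of arcs that are not mountains. Let $\Gamma$ be the union of these arcs, the claws, and the boundary of $\Sigma^\circ$. Perturb it slightly so that all feet and all ends of arcs are distinct. Then $\Gamma$ has $2x+4y$ branch points, all of degree three, so $\chi(\Gamma)=-x-2y$.

For a component $F$ of $\Sigma^\circ\setminus\Gamma$, let $e_F$ be the number of its corners at ends of arcs, and let $z_F$ be the number of its corners at centers of claws. Each $e_F$ is even. Also $\sum e_F=4x$ and $\sum z_F=3y$. Therefore
\[
\chi(\Sigma^\circ)=\chi(\Gamma)+\sum_F\chi(F)=\sum_F\Big(\chi(F)-\frac{e_F}{4}-\frac{2z_F}{3}\Big).
\]
The term of $F$ is at most $-z_F/6$, unless $F$ is a disk with $e_F+2z_F<4$. There are three such cases.
\begin{itemize}
\item $(e_F,z_F)=(0,0)$. Then $F$ is the whole interior of $\Sigma^\circ$, contrary to $y\geq1$.
\item $(e_F,z_F)=(0,1)$. Then $F$ is bounded by two legs of a claw and a part of one arc, contrary to Lemma~\ref{lem:loop}.
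\item $(e_F,z_F)=(2,0)$. Then $F$ is bounded by an arc and an interval of the boundary of a vortex disk. The arc is not a mountain, so before the perturbation this interval contains a mark. Each mark lies in at most two such intervals. Hence there are at most $4k$ such components, each contributing $1/2$.
\end{itemize}
So $\chi(\Sigma^\circ)\leq 2k-y/2$, and the bound follows from~\eqref{eq:chi}.
\end{proof}

\subsection{Clearing the center -- Proof of Theorem~\ref{thm:main}}\label{sub:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $L$ meets $D_m$, and put $\sigma=\lambda(k)+2$. We have $m-a\geq\beta/2-1$ and $\lambda(k)\geq k$. So if $c_0$ is large enough, then
\[
m-a\geq 2\sigma+6(\sigma+8k+2g+2b)+10 .
\]

A \emph{segment} is a subpath of $L$ whose ends are on $C_a$ and whose interior is non-empty and lies in $\inter(D_a)$. Since $D_a$ contains no terminal, every vertex of $L$ in $\inter(D_a)$ lies on a unique segment. Each segment splits $D_a$ into two closed disks, its \emph{sides}.

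Let $S_1$ be a segment that meets $D_m$, and let $\Delta_1$ be one of its sides. Suppose that $i<\sigma$ and that $S_i$ has a vertex of level at least $m-2i+2$. Apply Lemma~\ref{lem:short} to $\Delta_i$ and the cycle $C_{m-2i+1}$, with $\gamma\subseteq C_a$. It gives a segment $S_{i+1}$ with a vertex of level at least $m-2i$ in $\inter(\Delta_i)$. Let $\Delta_{i+1}$ be the side of $S_{i+1}$ contained in $\Delta_i$. In this way we obtain distinct segments $S_1,\dots,S_\sigma$, each meeting every $C_j$ with $a\leq j\leq m-2\sigma$.

By Lemma~\ref{lem:euler}, there are $\sigma$ multiples $j$ of $6$ between $a+3$ and $m-2\sigma-1$ such that $C_j$ carries no branching connector. Take these cycles as rows and the segments $S_i$ as columns. Their pieces lie in $\inter(D_a)$, so each piece meets at most one segment. This is a clean grid of order $\sigma$ on the set of all paths of $L$, contrary to Lemma~\ref{lem:grid}.
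\end{proof}

\subsection{The logarithm is necessary -- Proof of Theorem~\ref{thm:lower}}\label{sub:lower}

The construction makes two paths block each other's exits, an idea that goes back to Bienstock~\cite{Bie91}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
In a round disk $\Delta$, draw concentric circles $C_1,\dots,C_m$, from outermost to innermost. Draw a diameter, with a vertex at its center. Then do the following for $j=m,m-1,\dots,1$.

Place a vertex at each point where a curve drawn so far crosses $C_j$. Between any two consecutive such points, place one more vertex on $C_j$, called a \emph{gate}. This turns $C_j$ into a cycle. For each of its gates $c$, put two vertices $\rho_c$ and $\rho'_c$ just outside $C_j$ and join both to $c$. Through each of them draw a new thin curve that runs from the boundary of $\Delta$ to that vertex and back, crossing each of $C_1,\dots,C_{j-1}$ twice. All curves are pairwise disjoint.

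The number of crossings grows by a factor of five at each step, so there are $\Oh(5^m)$ vertices. Put vertices at the ends of the curves, and regard each curve as a path.

Order the gates so that gates on $C_i$ precede gates on $C_j$ whenever $i<j$. Using new edges outside $\Delta$, concatenate the curves through the vertices $\rho_c$ in this order, followed by the diameter. This is the red path. Concatenate the curves through the vertices $\rho'_c$ in the same order to obtain the blue path. These two paths form an induced linkage $L$, and all other vertices are gates. Before $\rho_c$, the red path is adjacent only to gates that precede $c$. The same holds for the blue path before $\rho'_c$.

Suppose that an equivalent induced linkage uses a gate, and let $c$ be the first such gate in the order. Its red path cannot leave $L$ before $\rho_c$, and its blue path cannot leave $L$ before $\rho'_c$. So $c$ has neighbors on both paths, a contradiction. Hence no gate is used, and the linkage is $L$.
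\end{proof}

\section{Induced paths in minor-free graphs}\label{sec:algo}

\subsection{Signatures}

Let $B\subseteq V(G)$. A \emph{trace} on $B$ is a pair $(U,M)$, where $U\subseteq B$ and $M$ is a loopless multigraph on $U$ of maximum degree at most two. A \emph{realization} of this trace is a family $(Z_e)_{e\in E(M)}$ of pairwise non-touching connected subsets of $V(G)\setminus B$ such that $N(Z_e)\cap U$ is the set of ends of $e$. The \emph{signature} $\sig(G,B)$ is the set of traces that have a realization. It is an induced version of the folio of~\cite{RS13}.

In an inclusion-minimal realization, each $Z_e$ induces a path that is joined to $U$ by exactly two edges, one at each end. So $U\cup\bigcup_e Z_e$ induces the union of $G[U]$ and a subdivision of $M$. We will use two rules, each of which takes time depending only on $|B|$.
\begin{itemize}
\item[(S1)] If $G=G_1\cup G_2$ and $V(G_1)\cap V(G_2)\subseteq B$, then $\sig(G,B)$ can be computed from the two signatures $\sig(G_i,B\cap V(G_i))$. This is because every $Z_e$ lies in one side.
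\item[(S2)] If $B'\subseteq B$, then $\sig(G,B')$ can be computed from $\sig(G,B)$ and $G[B]$. Indeed, cutting a minimal realization at its vertices in $B$ shows that $(U',M')\in\sig(G,B')$ if and only if the following holds. For some $(U,M)\in\sig(G,B)$ with $U\cap B'=U'$, the trace $(U',M')$ is realized in the union of $G[U]$ and the graph obtained from $M$ by subdividing each edge once.
\end{itemize}

We will prove the following.

\begin{theorem}\label{thm:sig}
For every $h$ there are a constant $c_h$ and a computable function $f_h$ such that $\sig(G,B)$ can be computed in time $f_h(|B|)\cdot n^{c_h}$ for $K_h$-minor-free graphs $G$.
\end{theorem}

This implies Theorem~\ref{thm:fpt}. Let $B$ be the set of terminals, and let $M$ consist of the pairs $s_it_i$ whose members are distinct and non-adjacent. The instance is positive if and only if no two terminal pairs touch and $(B,M)\in\sig(G,B)$. Similarly, for $|B|\geq2$, the set $B$ lies on an induced cycle (or path) if and only if adding the edges of $G[B]$ to $M$ gives a cycle (or path) through $B$ for some $(B,M)\in\sig(G,B)$.

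\subsection{Almost-embedded graphs}

We need two known results. The first combines the linear grid theorem for surfaces~\cite{DFHT05} with the main lemma of~\cite{GRS04}.

\begin{proposition}\label{prop:grid}
For every $g$ there is an $\varepsilon>0$ such that every graph of treewidth $w\geq2/\varepsilon$ drawn in a surface of Euler genus at most $g$ has, as a minor, a square grid of side at least $\lfloor\varepsilon w\rfloor$ whose inherited drawing lies in a closed disk bounded by its perimeter.
\end{proposition}

In a rooted branch decomposition of $G$, each tree edge $e$ determines a subgraph $G_e$, formed by the edges of $G$ below $e$. The \emph{middle set} of $e$ consists of the vertices incident with edges both inside and outside $G_e$. The width is the largest size of a middle set.

\begin{proposition}[Dorn, Fomin, and Thilikos~\cite{DFT12}]\label{prop:cat}
For every $h$ there is a polynomial-time algorithm that, given a $K_h$-minor-free graph $G$ and an integer $w$, either correctly reports that $G$ has a $w\times w$ grid minor, or outputs a rooted branch decomposition of width $\Oh_h(w)$ with the following property. For each tree edge $e$, the linkages of $G_e$ with all terminals in the middle set have only $2^{\Oh_h(w)}$ different patterns.
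\end{proposition}

\begin{lemma}\label{lem:noapex}
For all $g,b,d$ there are a constant $c$ and a computable function $f$ such that, given $B\subseteq V(G)$ and a $(g,b,d)$-embedding with flaps of $G$, we can compute $\sig(G,B)$ in time $f(|B|)\cdot n^{c}$.
\end{lemma}

\begin{proof}
Let $k=|B|\geq1$. Hidden constants depend only on $g,b,d$. We may assume that there is at least one vortex, possibly empty. Then a cycle bounds at most one disk that avoids the vortex disks.

\medskip\noindent\emph{Step 1: drawing the flaps that avoid $B$.}
Let $F$ be a flap with no vertex of $B$, and let $X$ be its set of attachments. Consider each $Y\subseteq X$ with $|Y|\geq2$ such that $Y=N(Z)\cap X$ for some connected set $Z\subseteq V(F)\setminus X$. For each such $Y$, add a vertex with neighborhood $Y$. Then delete $V(F)\setminus X$. The resulting flap can be drawn in its cell, and we make it part of $G_0$.

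This does not change the signature. In a minimal realization, in the old or the new graph, each component of the part inside $F-X$ runs between two vertices of $X$ that belong to the same $Z_e$. Since $|X|\leq3$, all these components belong to one $Z_e$. So we can exchange each of them for a connected set in the other graph with the same neighborhood in $X$.

From now on every flap contains a vertex of $B$, and $n$ is the number of vertices of the new graph.

\medskip\noindent\emph{Step 2: deleting irrelevant vertices.}
Form a graph $G^+$, drawn in $\Sigma$, from $G_0$ as follows. For each vortex, add a cycle along the boundary of its disk, with a vertex at every point $\omega_i$. For each flap, add a \emph{hub} in its cell, adjacent to its attachments. In a tree decomposition of $G^+$, we can replace each $\omega_i$ by $X_i$ and each hub by the vertex set of its flap. This shows that $\tw(G)+1\leq d\cdot(\tw(G^+)+1)$.

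The \emph{site} of $u\in B$ is $u$ itself if $u\in V(G_0)$, and is the hub of its flap if $u$ lies in a flap but not in $G_0$. Other vertices of $B$ have no site. A vertex of $G^+$ is \emph{near} if it is within distance two of a site. All hubs and attachments are near, and so is every vertex of $G_0$ that lies in $N[B]$ and in no vortex. Put
\[
\alpha=\lceil c_0\lambda(2d)\log n\rceil+5k
\qquad\text{and}\qquad
\beta=\lceil c_0(\lambda(k)+g+b)\rceil .
\]
A nest of $\alpha+\beta$ cycles of $G^+$ is \emph{good} for a vertex $v$ of $G^+$ if $v\in\inter(D_{\alpha+\beta})$ and $D_{\alpha+1}$ contains no near vertex. We claim that in this case $\sig(G-v,B)=\sig(G,B)$.

A ball of radius two meets at most five cycles of the nest. Discard the cycles that contain a near vertex. These are at most $5k$ of the first $\alpha$. The remaining cycles lie in $G_0$ and avoid all flaps and $N[B]$.

Take a minimal realization of a trace $(U,M)$. It forms an induced linkage $L$ with at most $k$ paths, whose terminals lie in $N(B)$. Let $G'$ be the subgraph induced by the vertices of $L$ and of the remaining cycles. Each flap meets $G'$ in a subgraph of $L$, and this union of paths can be drawn in the cell. So $G'$ has a $(g,b,d)$-embedding without flaps. No terminal of $L$ lies in $D_{\alpha+1}$, since that disk contains no near vertex and hence no cell.

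Theorem~\ref{thm:main} gives an equivalent induced linkage in $G'$ that avoids $v$. The only vertices of $G'$ adjacent to $U$ are the terminals of $L$. So the new linkage also realizes $(U,M)$. This proves the claim, as the other inclusion is trivial.

We can test in polynomial time whether $v$ has a good nest. Start with $D=\{v\}$. Repeatedly replace $D$ by the smallest closed disk that is bounded by a cycle of $G^+$, contains $D$ in its interior, and avoids the vortex disks. If such a disk exists, its boundary is a block of the boundary of the face containing $D$ in the graph obtained by deleting the vertices in $D$. These greedy disks are contained in the corresponding disks of any nest around $v$, so they form a good nest if there is one. We delete vertices that have a good nest until none is left.

\medskip\noindent\emph{Step 3: bounding the treewidth.}
Apply Proposition~\ref{prop:grid} to $G^+$. Concentric cycles of the grid lift to disjoint cycles of $G^+$ that bound nested disks, and disjoint subgrids give disjoint disks. Each vortex disk is the closure of a face of $G^+$. So one of $b+1$ disjoint subgrids encloses no vortex. After removing its perimeter, we have a grid of side $\Omega(\tw(G^+))-\Oh(1)$ in a disk that avoids the vortex disks.

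Suppose that its side is at least $2\alpha+(k+1)(2\beta+10)$. Then the part inside its $\alpha$ outer cycles contains $k+1$ disjoint subgrids of side $2\beta+10$, and the disk of one of them contains no site. The third concentric cycle of this subgrid bounds a disk with no near vertex. That cycle, the next $\beta-1$ cycles, and the $\alpha$ outer cycles form a good nest for some vertex, a contradiction. Hence
\[
\tw(G)<w\quad\text{for some}\quad w=\Oh(\alpha+k\beta)=\Oh(\log n)+f_1(k),
\]
where $f_1$ is computable.

\medskip\noindent\emph{Step 4: dynamic programming.}
By Proposition~\ref{prop:jw}, $G$ excludes a clique minor whose order depends only on $g,b,d$. It has no $w\times w$ grid minor, so Proposition~\ref{prop:cat} returns a branch decomposition.

Fix a trace $(U,M)$ and ignore the edges inside $B$. A \emph{partial solution} at a tree edge $e$ is a set $S\subseteq V(G_e)\setminus B$ satisfying the following. The subgraph of $G_e$ induced by $S\cup U$ has maximum degree at most two, it has no cycle within $S$, and every vertex of $S$ outside the middle set has degree exactly two in it. Cut this subgraph at $U$ into paths. The \emph{state} of $S$ records which vertices of the middle set lie in $S$, their degrees, and the pairs of ends of these paths.

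At most $2k$ of the paths have an end in $U$, and there are $(w+k)^{\Oh(k)}$ possibilities for their ends. The other paths form a linkage with all terminals in the middle set, so there are $2^{\Oh(w)}$ possibilities for them. Thus at most $2^{\Oh(w)}(w+k)^{\Oh(k)}$ states occur at $e$, and we store only those.

The states at a tree edge are obtained by combining all pairs of states at its two children that agree on their common vertices. We discard combinations that violate the degree conditions or close a cycle within $S$. At the root, we accept if the paths realize $M$.

Since $w=\Oh(\log n)+f_1(k)$ and $(\log n)^{\Oh(k)}\leq k^{\Oh(k)}\cdot n$, the total time is $f(k)\cdot n^{\Oh(1)}$.
\end{proof}

\begin{lemma}\label{lem:apex}
Lemma~\ref{lem:noapex} remains true if we are given a set $A\subseteq V(G)$ of at most $d$ vertices and a $(g,b,d)$-embedding with flaps of $G-A$ only.
\end{lemma}

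\begin{proof}
By (S2) we may assume that $A\subseteq B$. Fix a trace $(U,M)$. In a minimal realization, at most $2|A|$ vertices have a neighbor in $A\cap U$. For each set $Y\subseteq V(G)\setminus B$ with $|Y|\leq2|A|$, let $G_Y$ be obtained from $G$ by deleting $A\setminus U$ and $N(A\cap U)\setminus(B\cup Y)$. The trace is realized in $G$ if and only if it is realized in some $G_Y$.

Lemma~\ref{lem:noapex} computes $\sig(G_Y-A,(B\cup Y)\setminus A)$. In $G_Y$, all neighbors of $A\cap U$ lie in $B\cup Y$. So (S1) and (S2) tell us whether $(U,M)$ is realized in $G_Y$. There are $\Oh(n^{2d})$ sets $Y$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sig}}

We use the Graph Minor Structure Theorem~\cite{RS16} in the form of~\cite[Theorem~4]{DKMW12}. The vertices, edges, and facial triangles along which children are attached there become our cells. For polynomial-time constructions see~\cite{DHK05,GKR13,GSW25}.

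\begin{proposition}\label{prop:gmst}
For every $h$ there are an integer $d\geq3$ and a polynomial-time algorithm that, given a $K_h$-minor-free graph $G$, outputs a rooted tree decomposition with bags $V_t$ and the following data. For each node $t$, it gives a set $A_t\subseteq V_t$ with $|A_t|\leq d$ and a $(d,d,d)$-embedding of $G[V_t]-A_t$ with flaps that consist only of their attachments. For each child $t'$ of $t$, the set $(V_t\cap V_{t'})\setminus A_t$ is contained in one bag of a vortex or in one flap of this embedding.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:sig}]
For a node $t$, let $G_t$ be the subgraph induced by the bags of $t$ and its descendants. Let $\mu_t$ be the intersection of $V_t$ with the bag of the parent of $t$, or the empty set if $t$ is the root. Then $|\mu_t|\leq2d$. Put $B_t=\mu_t\cup(B\cap V(G_t))$. We compute $\sig(G_t,B_t)$ from the leaves upwards. At the root, this is $\sig(G,B)$.

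Call a child $t'$ of $t$ \emph{special} if $V(G_{t'})\setminus\mu_{t'}$ meets $B$. There are at most $|B|$ special children. Let $G^*$ be obtained from $G_t$ by deleting $V(G_{t'})\setminus\mu_{t'}$ for all special children $t'$. Let $B^*$ consist of $B_t\cap V(G^*)$ and the sets $\mu_{t'}$ of the special children. Then $|B^*|=\Oh_h(|B|+1)$. By (S1) and (S2), it suffices to compute $\sig(G^*,B^*)$.

For every other child $t'$ we have $B_{t'}=\mu_{t'}$. Assign $t'$ to a vortex bag or flap $X$ with $\mu_{t'}\subseteq X\cup A_t$. For each such $X$, let $G_X$ be the union of $G[X\cup A_t]$ and the graphs $G_{t'}$ assigned to $X$. By (S1), we can compute $\sig(G_X,X\cup A_t)$.

Only finitely many signatures exist on sets of at most $2d$ vertices. For each one that occurs in some graph, fix such a graph as its representative. This finite list depends only on $h$ and is built into the algorithm. Replace the vertices of $G_X$ outside $X\cup A_t$ by the corresponding part of the representative, keeping all edges of $G[V_t]$. By (S1) and (S2), this does not change $\sig(G^*,B^*)$.

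Add the new vertices to the bag or flap $X$. The resulting graph has polynomial size. After deleting $A_t$, it has an embedding with flaps whose parameters depend only on $h$. Lemma~\ref{lem:apex} now computes $\sig(G^*,B^*)$ within the claimed time.
\end{proof}

\section{Hardness of scattered linkages in minor-free graphs}\label{sec:hard}

\subsection{An intermediate step}

Consider a multigraph whose edges have colors $1,2,3$, with terminals $s_c,t_c$ for each color $c$. A \emph{colored solution} consists of three vertex-disjoint paths, where path $c$ joins $s_c$ to $t_c$ and uses only edges of color $c$. For planar graphs, Schrijver's method~\cite{Sch94} finds one in polynomial time. A single vortex makes the problem hard.

\begin{lemma}\label{lem:colored}
Given a CNF formula with $\nu\geq1$ variables and $m\geq1$ clauses, we can construct in polynomial time an edge-colored multigraph $H$ of size $\Oh(\nu m)$, with a $(0,1,8)$-embedding, that has a colored solution if and only if the formula is satisfiable.
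\end{lemma}

\begin{proof}
Let the variables be $x_1,\dots,x_\nu$. For $1\leq a\leq4\nu$, \emph{column} $a$ consists of vertices $p_{a,0},\dots,p_{a,m}$. Odd columns have the \emph{palette} $\{1,2\}$ and even columns have the palette $\{3\}$. Joining two vertices by a palette means adding one edge of each of its colors.

\medskip\noindent\emph{The planar part.}
For $1\leq a<4\nu$ and $1\leq j\leq m$, add a \emph{slot} $q_{a,j}$. Join it to $p_{a,j-1}$ and $p_{a,j}$ by the palette of column $a$. Join it to $p_{a+1,j-1}$ and $p_{a+1,j}$ by the palette of column $a+1$.

If clause $j$ contains $x_i$, add a \emph{literal edge} $p_{4i-3,j-1}\,p_{4i-3,j}$ of color $1$. If it contains $\neg x_i$, add such an edge of color $2$.

Placing $p_{a,j}$ at $(a,j)$ and $q_{a,j}$ at $(a+\frac12,j-\frac12)$ gives a plane drawing. The vertices $p_{1,0},\dots,p_{4\nu,0},p_{4\nu,m},\dots,p_{1,m}$ appear in this order around its outer face.

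\medskip\noindent\emph{The vortex.}
For $a\equiv1,2\pmod4$, join $p_{a,m}$ to $p_{a+2,m}$ by the palette of column $a$. For $1\leq i<\nu$, add an edge $p_{4i,0}\,p_{4i+2,0}$ of color $3$. Put $s_3=p_{2,0}$ and $t_3=p_{4\nu,0}$.

Add vertices $y_1,\dots,y_\nu$, and vertices $z^c_0,\dots,z^c_\nu$ for each $c\in\{1,2\}$. Put $s_c=z^c_0$ and $t_c=z^c_\nu$. For each $i$ and $c\in\{1,2\}$, add the following edges of color $c$:
\[
z^c_{i-1}y_i,\qquad y_iz^c_i,\qquad z^c_{i-1}p_{4i-3,0},\qquad p_{4i-1,0}z^c_i .
\]
For $4i-3\leq a\leq4i$, the bag of $p_{a,0}$ is $\{p_{a-2,0},p_{a-1,0},p_{a,0},y_i,z^1_{i-1},z^1_i,z^2_{i-1},z^2_i\}$. The bag of $p_{a,m}$ is $\{p_{a,m},p_{a+1,m},p_{a+2,m}\}$. Undefined vertices are omitted. This gives a $(0,1,8)$-embedding.

\medskip\noindent\emph{Correctness.}
The two columns next to a slot have disjoint palettes, so a path of one color cannot change columns at a slot. Hence path $3$ runs through all even columns. For $c\in\{1,2\}$, path $c$ goes from $z^c_{i-1}$ to $z^c_i$ either through $y_i$ or through all of columns $4i-3$ and $4i-1$.

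In a colored solution, exactly one of paths $1$ and $2$ runs through these two columns, since only one of them can use $y_i$. Set $x_i$ to true if it is path $1$, and to false otherwise. Fix a clause $j$. In each of the $4\nu$ columns, some path goes from $p_{a,j-1}$ to $p_{a,j}$, through a slot or along a literal edge. Only $4\nu-1$ slots are available for this. So a literal edge is used, and its literal satisfies clause $j$.

Conversely, take a satisfying assignment. Send path $1$ through columns $4i-3$ and $4i-1$ if $x_i$ is true, and path $2$ otherwise. Send the other path through $y_i$. For each clause $j$, choose a true literal and use its edge, in column $a^*$ say. Every column $a<a^*$ uses the slot $q_{a,j}$, and every column $a>a^*$ uses $q_{a-1,j}$. This is a colored solution.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hard}}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
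The problem is clearly in {\sf NP}. Let $r\geq2$, and let $H$ be given by Lemma~\ref{lem:colored}. Obtain $H'$ by replacing each edge $e$ of $H$ with a path of length $2r+2$, whose middle vertex we call $v_e$.

To obtain $G$, add three vertices $a_1,a_2,a_3$. Make $a_c$ adjacent to $v_e$ for every edge $e$ of color $c$. Join $a_c$ to $s_c$ by a new path of length $r-1$, and to $s_{c+1}$ by a new path of length $r$, with indices modulo $3$.

The graph $G-\{a_1,a_2,a_3\}$ is a subdivision of $H$ with pendant paths. By Proposition~\ref{prop:jw}, $G$ is therefore $K_h$-minor-free for an absolute constant $h$.

Suppose that $P_1,P_2,P_3$ are pairwise at distance more than $r$, where $P_c$ joins $s_c$ to $t_c$. The vertex $a_c$ is within distance $r$ of both $s_c$ and $s_{c+1}$, so it lies on none of the paths. Hence the paths lie in $H'$. If $e$ has color $c$, then $v_e$ is within distance $r$ of $s_c$, so only $P_c$ can use $e$. We obtain a colored solution.

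Conversely, let $P_1,P_2,P_3$ be the paths of $H'$ that correspond to a colored solution. Suppose that a path $R$ of length at most $r$ joins two of them. In $H'$, these paths are at distance at least $2r+2$, so $R$ contains some $a_c$. Any two of $a_1,a_2,a_3$ are at distance at least $2r-1>r$, so $R$ contains exactly one of them.

One end of $R$ lies on a path $P_{c'}$ with $c'\neq c$. In $H'$, this path is at distance more than $r$ from $s_c$ and from every $v_e$ of color $c$. So $R$ must reach $a_c$ along the path of length $r$ from $s_{c+1}$. It needs at least one more edge after $a_c$, a contradiction.
\end{proof}

The graph $G$ has $N=\Oh_r(\nu m)$ vertices. With the Sparsification Lemma, the reduction rules out running time $2^{o(\sqrt N)}$ under the Exponential Time Hypothesis. Moreover, the colors force the pairing of the terminals. So the problem stays hard if we only ask for three $r$-scattered paths from $\{s_1,s_2,s_3\}$ to $\{t_1,t_2,t_3\}$.

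\subsection{Predicates for induced paths}

We finish by showing that Theorem~\ref{thm:fpt} has no first-order extension of the kind proved in~\cite{GST23} for $r=0$. Let $\mathsf{idp}(x,y,x',y')$ state that there are two non-touching paths, from $x$ to $y$ and from $x'$ to $y'$.

\begin{proposition}\label{prop:logic}
Model checking for first-order logic with $\mathsf{idp}$, parameterized by the length of the formula, is ${\sf AW}[*]$-hard on vertex-colored graphs that become planar after deleting two vertices.
\end{proposition}

\begin{proof}
We reduce from first-order model checking on an arbitrary graph $F$ with vertex set $\{1,\dots,n\}$. Subdivide every edge of the $n\times n$ grid once. Add two adjacent vertices $u$ and $u'$. Join $u$ to the vertices that subdivide vertical edges, and $u'$ to those that subdivide horizontal edges.

Deleting $N[u]$ leaves exactly the rows. So $\mathsf{idp}(u,u,x,y)$ says that grid vertices $x$ and $y$ are in the same row. Likewise, $\mathsf{idp}(u',u',x,y)$ says that they are in the same column.

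Use four colors to mark $u$, $u'$, the diagonal vertices, and the vertices $(i,j)$ with $ij\in E(F)$. Two diagonal vertices $x$ and $y$ represent adjacent vertices of $F$ if and only if a vertex of the fourth color lies in the row of $x$ and the column of $y$. This translates each sentence about $F$ into one whose length is larger by a constant factor.
\end{proof}

\end{document}
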